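\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\rme}{{\rm e}}
\newcommand{\ci}{{\rm i}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\sG}{{\mathsf G}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\Gm}{G^{\rm m}}
\newcommand{\Gd}{G^{\rm d}}

\begin{document}

\title{Superdiffusive Limit for a Quantum Particle\\ in a Decaying Random Potential}
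\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Schr\"odinger operator on $\Z^d$, $d\ge2$, with an independent Gaussian potential of size $\lambda|x|^{-\alpha}$, $0<\alpha<1/2$. The coupling $\lambda>0$ is arbitrary and fixed. We prove that, almost surely and for every initial state, the position at time $t$ divided by $t^{1/(2-2\alpha)}$ converges in distribution in the Ces\`aro sense. The limit is a mixture over the energy of fundamental solutions of $\partial_tp=D\,\nabla\cdot(|X|^{2\alpha}\nabla p)$, with $D$ given by the golden rule.
\end{abstract}

\tableofcontents

\section{Introduction}

A quantum particle in a weak random potential travels freely for one mean free path and is then scattered. After many such events it is expected to diffuse. If the strength of the disorder varies slowly in space, then so does the diffusivity. The standard example of such a medium is the lattice operator
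\begin{equation}\label{eq:intro}
 H=H_0+\lambda g_x|x|^{-\alpha},
\end{equation}
where $H_0$ is the nearest neighbour hopping and the $g_x$ are independent and centred.

By the golden rule, the mean free path near $x$ is of order $\lambda^{-2}|x|^{2\alpha}$. For $\alpha>1/2$ an outgoing particle suffers only finitely many collisions, and its motion should become free. For $\alpha<1/2$ the mean free path at large distances is much shorter than $|x|$, and the collisions never stop. Kinetic theory then predicts for the density at energy $E$ the equation
\begin{equation}\label{eq:heat}
 \partial_tp=D(E)\,\nabla\cdot\bigl(|X|^{2\alpha}\nabla p\bigr).
\end{equation}
The distance covered in time $t$ would thus be $t^{1/(2-2\alpha)}$, with an exponent which takes every value between the diffusive $1/2$ and the ballistic $1$. We will prove this prediction, including the value of $D(E)$, for Gaussian disorder and in the sense of time averages. It holds for all $d\ge2$, $0<\alpha<1/2$ and $\lambda>0$.

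In one dimension the kinetic picture is wrong, since for $\alpha<1/2$ the spectrum is pure point, see \cite{KLS}. In higher dimensions most of what is known concerns the free side of the threshold. Bourgain \cite{B1} constructed the wave operators on $\Z^2$ for $\alpha>1/2$, and Damanik and Zhao \cite{DZ} proved ballistic transport for potentials of size $o(|x|^{-1})$. Below the threshold, extended states of a renormalized operator in $d\ge5$ were found by Bourgain \cite{B2} for $\alpha>1/3$ and by Liu, Shi and Zhang \cite{LSZ} for $\alpha>1/4$. For $d=2$, $0<\alpha<1/2$ and small $\lambda$, Chen \cite{Chen} bounded the localization lengths from below by $\lambda^{-(2-\epsilon)/(1-2\alpha)}$, which is essentially the distance to the first collision. To our knowledge, neither the transport exponent nor a limit law has been determined for any $0<\alpha<1/2$ in $d\ge2$.

Much more work has been done on stationary disorder, $\alpha=0$. In the limit $\lambda\to0$, Erd\H{o}s and Yau \cite{EY} derived the linear Boltzmann equation. Diffusion somewhat beyond the kinetic time scale was established by Erd\H{o}s, Salmhofer and Yau \cite{ESY}, and by Black, Drogin and Hern\'andez \cite{BDH}. Two recent preprints of OpenAI report absolutely continuous spectrum at fixed weak disorder for $d\ge3$ \cite{OA1} and pure point spectrum for $d=2$ \cite{OA2}. Building on the first of these, Yang and Yin \cite{YY} prove delocalization on tori of polynomial size for $d\ge3$, and Gao \cite{Gao} proposes a proof of diffusion at fixed weak disorder for $d=3$, in an interval near the band edge. These results do not apply to (\ref{eq:intro}). The model is not translation invariant, and the particle starts precisely where the disorder is not weak.

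Our proof does share its basic scheme with these works. The disorder is built up by Brownian motions while an absorbing term is removed. This is the characteristic flow of von Soosten and Warzel \cite{vSW}, developed for band matrices in \cite{DY,YauYin}. One regards the squared resolvent entries as the conductances of a network, follows the inverse of its Laplacian, and uses it to bound the fourth moments of the resolvent. This idea is due to \cite{OA1} and is explained in \cite{YY}; the evolution of the network energy is also central in \cite{Gao}. We use no estimate from these papers. To handle (\ref{eq:intro}) we let the flow act only in a shell which moves outwards, and we compare the network with an inhomogeneous random walk, with a relative error that tends to zero. A separate argument then leads from this comparison, which holds in operator norm, to the single wave emitted from the origin.

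The next section contains the precise statement and a plan of the proof.

\section{Main result}

\subsection{Decaying random potential}

Let $d\ge2$, $0<\alpha<1/2$ and $\lambda>0$, and set
\[
 \beta=2-2\alpha\in(1,2).
\]
On $\ell^2(\Z^d)$ we consider
\begin{equation}
 H=H_0+V,\qquad (H_0\psi)_x=\sum_{|y-x|=1}\psi_y,\qquad
 V_x=\frac{\lambda g_x}{\max(1,|x|)^{\alpha}},
\end{equation}
where the $g_x$ are independent standard Gaussian variables and $|x|$ is the Euclidean norm. Almost surely $V_x\to0$ at infinity. Thus $H$ is bounded, and its spectrum outside $[-2d,2d]$ is discrete. We write $R(z)=(H-z)^{-1}$ and $\psi(t)=\rme^{-\ci tH}\psi$, and we denote the spectral measure of $\psi$ by $\mu_\psi$.

\subsection{Diffusion coefficient and limit equation}

The dispersion relation is $e(k)=2\sum_j\cos k_j$, $k\in(\R/2\pi\Z)^d$, and $\rmd k$ is normalized to total mass one. An energy $E\in(-2d,2d)$ is called {\em regular\/} if $E\ne0$ and $E\notin2d+4\Z$. On the regular energies the functions
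\begin{equation}
 \cN(E)=\int\rmd k\,\delta(e(k)-E),\qquad
 \Phi(E)=\int\rmd k\,(\partial_1e(k))^2\,\delta(e(k)-E)
\end{equation}
are smooth and positive, and we define
\begin{equation}\label{eq:D}
 D(E)=\frac{\Phi(E)}{2\pi\lambda^2\cN(E)^2}.
\end{equation}
This is the mean square $\Phi/\cN$ of one velocity component, divided by the collision rate $2\pi\lambda^2\cN$. For all other $E\in\R$ we put $D(E)=0$.

Let $\cL=\nabla\cdot|X|^{2\alpha}\nabla$. By direct differentiation, the probability measures
\begin{equation}\label{eq:p}
 p_t(\rmd X)=c_{d,\beta}\,t^{-d/\beta}\exp\Bigl(-\frac{|X|^\beta}{\beta^2t}\Bigr)\rmd X,\quad t>0,\qquad p_0=\delta_0,
\end{equation}
solve $\partial_tp=\cL p$ on $\R^d$. Here $c_{d,\beta}$ is the normalizing constant.

\subsection{Main Theorem}

\begin{theorem}\label{th:main}
With probability one, for every $\psi\in\ell^2(\Z^d)$ and every bounded continuous function $f$ on $\R^d$,
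\begin{equation}\label{eq:main}
 \lim_{\theta\to\infty}\frac1\theta\int_0^\theta\rmd t\sum_{x\in\Z^d}f\Bigl(\frac{x}{t^{1/\beta}}\Bigr)|\psi(t)_x|^2
 =\int_\R\mu_\psi(\rmd E)\int_{\R^d}p_{D(E)}(\rmd X)\,f(X).
\end{equation}
\end{theorem}

The limit depends on the realization only through $\mu_\psi$. We will see in Lemma~\ref{th:ac} that its atom at $X=0$ comes only from the bound states outside $[-2d,2d]$, and that every $\psi=\delta_x$ has a nonzero component in the band. A particle with energy in the band is therefore found at a distance of the exact order $t^{1/(2-2\alpha)}$ for most times, and its distribution on that scale is not Gaussian. In particular, the exponent $1/2$ in Bourgain's scattering theorem cannot be lowered.

\begin{corollary}
With probability one, there is no $\phi\ne0$ for which $\rme^{\ci tH}\rme^{-\ci tH_0}\phi$ converges in norm as $t\to\infty$.
\end{corollary}

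\begin{proof}
If the limit is $\psi$, then $\norm{\psi(t)-\rme^{-\ci tH_0}\phi}\to0$. Since $\nabla e\ne0$ almost everywhere, the free evolution leaves any ball of radius $o(t)$. The left hand side of (\ref{eq:main}) thus vanishes for all compactly supported $f$, and $\psi=0$.
\end{proof}

Let us also say what is not proved. We do not remove the time average. For the moments of the position, Theorem~\ref{th:main} gives lower bounds of the expected order, but no upper bounds. The proof uses the Gaussian distribution, and it does not cover $\alpha=1/2$, where the mean free path is comparable to $|x|$.

The argument is presented from the top down. Section~\ref{sec:main} reduces the theorem to Proposition~\ref{th:key}, which concerns the resolvent at one energy after the disorder has been weakened in a small core. In Section~\ref{sec:front} we introduce the flow and the comparison walk, state the estimates we need for them, and deduce the Proposition. The deterministic estimates are proved in Section~\ref{sec:walk} and the probabilistic ones in Section~\ref{sec:flow}. The appendices contain the bounds for the free Green function and a uniqueness statement for the limit equation.

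\section{Proof of the Main Theorem}\label{sec:main}

Fix a smooth nondecreasing function $\varrho$ with $\varrho=1$ on $[0,1]$ and $\varrho(r)=r$ for $r\ge2$. For a {\em core radius\/} $r_0\ge1$, let $H^{(r_0)}$ be the operator with the potential $\lambda g_x\,(r_0\varrho(|x|/r_0))^{-\alpha}$, and let $R^{(r_0)}$ be its resolvent. The difference $H-H^{(r_0)}$ is supported in the {\em core\/} $\{|x|\le2r_0\}$ and is bounded by $C\sup_x|V_x|$. To an averaging time $\theta$ we associate
\begin{equation}\label{eq:scales}
 L=\theta^{1/\beta},\qquad \eta=\frac1{2\theta},\qquad r_0=\exp\sqrt{\ln L}.
\end{equation}
Thus $r_0$ grows faster than any power of $\ln L$ and more slowly than any power of $L$.

Let $\cU$ be the space of real, compactly supported functions $U$ on $\R^d$ which are smooth away from the origin and equal $U(0)+A|X|^\beta$ near it, for some constant $A$. Near the origin $\cL U=A\beta d$, and we regard $\cL U$ as a continuous function on $\R^d$. An event is said to have {\em high probability\/} if its complement has probability $O(L^{-n})$ for every $n$.

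\begin{proposition}\label{th:key}
Let $E$ be regular and $U\in\cU$. There is $c>0$ such that with high probability, for $z=E+\ci\eta$ and all $y,y'$ in the core,
\begin{gather}
 \im R^{(r_0)}_{00}(z)\ge\tfrac12\pi\cN(E),\label{eq:key1}\\
 \bigl|R^{(r_0)}_{yy'}(z)-R^{(r_0)}_{yy'}(E+\ci\eta/2)\bigr|\le L^{-c},\label{eq:key2}\\
 \Bigl|\eta\sum_x\bigl(U-D(E)\cL U-U(0)\bigr)(x/L)\,\overline{R^{(r_0)}_{xy}(z)}\,R^{(r_0)}_{xy'}(z)\Bigr|\le L^{-c}.\label{eq:key3}
\end{gather}
\end{proposition}

The Proposition is proved in Section~\ref{sec:front}, and the following Lemma in Appendix~\ref{sec:unique}.

\begin{lemma}\label{th:unique}
Let $D>0$ and $a\ge0$. If a finite positive measure $\nu$ on $\R^d$ satisfies $\int\rmd\nu\,(U-D\cL U)=aU(0)$ for all $U\in\cU$, then $\nu=a\pi_D$, where $\pi_D=\int_0^\infty\rmd\tau\,\rme^{-\tau}p_{D\tau}$.
\end{lemma}

Choose a countable subset of $\cU$ which is dense for the norm $\norm U_\infty+\norm{\cL U}_\infty$. By the Borel--Cantelli lemma and Fubini's theorem, almost surely the following is true for almost every $E\in[-2d,2d]$: for each $U$ in this subset, (\ref{eq:key1})--(\ref{eq:key3}) hold for all large integers $\theta$.

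The core will be restored by means of a crude bound. For any self-adjoint $H'$ on $\ell^2(\Z^d)$, with resolvent $R'$, let
\[
 \Psi(H',E)=\sup_{\eta>0}\,\sup_{x,y}\frac{|R'_{xy}(E+\ci\eta)|}{(1+|x|)^{d+1}(1+|y|)^{d+1}}.
\]
The maximal Cauchy transform of a complex measure of total variation at most one exceeds $a$ on a set of Lebesgue measure at most $C/a$. Summing this weak type inequality over $x,y$ gives
\begin{equation}\label{eq:weak}
 {\rm Leb}\{E:\Psi(H',E)>a\}\le C_d/a.
\end{equation}

\subsection{The spectral measure}

To integrate over the energy, we have to know that sets of Lebesgue measure zero can be ignored.

\begin{lemma}\label{th:ac}
Almost surely, $\im R_{xx}(E+\ci0)>0$ for all $x$ and almost every $E\in[-2d,2d]$, and the spectrum of $H$ in $[-2d,2d]$ is purely absolutely continuous.
\end{lemma}

\begin{proof}
Let $L_j,\eta_j,r_j$ be the scales (\ref{eq:scales}) for $\theta=2^j$, and let $z_j=E+\ci\eta_j$, $H^j=H^{(r_j)}$ and $R^j=R^{(r_j)}$. Since $\sum_j1/r_j<\infty$, (\ref{eq:weak}) shows that for almost every $E$ we have $\Psi(H^j,E)\le r_j$ for all large $j$. For $i\ge j$ and $W=H^j-H^i$, the resolvent identities give
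\[
 R^j(z_i)-R^j(z_{i+1})=(1-R^j(z_i)W)\bigl(R^i(z_i)-R^i(z_{i+1})\bigr)(1-WR^j(z_{i+1})).
\]
By (\ref{eq:key2}) the $00$-entry is $O(r_i^CL_i^{-c})$. The sum of these bounds over $i\ge j$ tends to zero as $j\to\infty$, so (\ref{eq:key1}) implies $\im R^j_{00}(E+\ci0)>0$ for large $j$. Now $R^j(z)\delta_0=R(z)\phi$, where $\phi=\delta_0+(H-H^j)R^j(z)\delta_0$ has fixed finite support and stays bounded as $\eta\to0$. Since $\eta\norm{R(z)\delta_x}^2=\im R_{xx}(z)$, it follows that $\im R_{xx}(E+\ci0)>0$ for some $x$.

The rest is the argument of Jak\v{s}i\'c and Last \cite{JL}, which is short in our setting. For neighbours $x,y$, the $2\times2$ block of $R(z)$ equals $B=({\rm diag}(V_x,V_y)-\Sigma(z))^{-1}$, where $\Sigma$ is a matrix Herglotz function independent of $V_x,V_y$. As $\Sigma_{xy}\to-1$ at infinity, for almost every $E$ the boundary value $\Sigma$ exists and $\Sigma_{xy}\ne0$. We have $\im B=B^*(\im\Sigma)B$, and the first column of $B$ is proportional to $(V_y-\Sigma_{yy},\Sigma_{xy})$. If $\im\Sigma\ne0$, this vector lies in the kernel of $\im\Sigma$ for at most one value of $V_y$. Hence, almost surely and for almost every $E$, each of $\im R_{xx}>0$ and $\im R_{yy}>0$ is equivalent to $\im\Sigma\ne0$. This proves the first claim.

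Finally, $R_{xx}=(V_x-\Sigma_x)^{-1}$ with $\Sigma_x$ independent of $V_x$. The singular part of $\mu_{\delta_x}$ is carried by the set where $\Sigma_x(E+\ci0)$ exists and is real. This set does not depend on $V_x$, and its intersection with $[-2d,2d]$ is Lebesgue null. The spectral averaging formula $\int\rmd V_x\,\mu_{\delta_x}={\rm Leb}$, see \cite{SW}, shows that almost surely this intersection has $\mu_{\delta_x}$-measure zero.
\end{proof}

\subsection{The limit at a fixed energy}

Let $\psi$ have finite support, and define
\[
 \nu_{\theta,E}=\frac\eta\pi\sum_x|(R(E+\ci\eta)\psi)_x|^2\,\delta_{x/L}.
\]
The mass of this measure is the Poisson integral of $\mu_\psi$, and it converges to the density $\mu_\psi'(E)$ for almost every $E$. For large $\theta$ we have $R\psi=R^{(r_0)}\phi$, where $\phi=\psi-(H-H^{(r_0)})R\psi$ is supported in the core. If $\Psi(H,E)<\infty$, then $\norm\phi_1=O(r_0^C)$. As $r_0^{2C}L^{-c}\to0$, (\ref{eq:key3}) gives
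\[
 \int\rmd\nu_{\theta,E}\,(U-D(E)\cL U)\to\mu_\psi'(E)\,U(0)
\]
along integers $\theta$, first for the countable family and then for all $U\in\cU$. By Lemma~\ref{th:unique}, every vague limit point of $\nu_{\theta,E}$ equals $\mu'_\psi(E)\pi_{D(E)}$. No mass is lost, and therefore
\begin{equation}\label{eq:fixedE}
 \nu_{\theta,E}\to\mu_\psi'(E)\,\pi_{D(E)}\quad\text{weakly, for almost every }E\in[-2d,2d].
\end{equation}

\subsection{Time averages}

By Plancherel's theorem,
\begin{equation}\label{eq:abel}
 \frac1\theta\int_0^\infty\rmd t\,\rme^{-t/\theta}\sum_xf(x/L)|\psi(t)_x|^2=\int_\R\rmd E\int\rmd\nu_{\theta,E}\,f.
\end{equation}
By Lemma~\ref{th:ac}, the integral of the mass of $\nu_{\theta,E}$ over $[-2d,2d]$ converges to the integral of $\mu'_\psi$. The masses thus converge in $L^1([-2d,2d])$, and (\ref{eq:fixedE}) may be integrated. The absolutely continuous component of $\psi$ does not contribute in the limit to the integral over $|E|>2d$. The pure point component has a precompact orbit, and so this integral tends to $f(0)\mu_\psi(\{|E|>2d\})$. We conclude that (\ref{eq:abel}) converges to $\int\mu_\psi(\rmd E)\int\rmd\pi_{D(E)}f$, where $\pi_0=\delta_0$.

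The restriction to integers can be dropped, because the time weights for $\theta$ and $\lfloor\theta\rfloor$ differ by $O(1/\theta)$ in $L^1$ and the ratio of the two length scales tends to one. The restriction to finitely supported $\psi$ can be dropped as well, because the left hand side of (\ref{eq:abel}) and its limit are quadratic forms bounded by $\norm f_\infty$.

Now apply the result with $\theta/n$ and $f(\,\cdot\,/n^{1/\beta})$, $n=1,2,\ldots$. It says that the measures
\[
 \rme^{-\tau}\rmd\tau\sum_x|\psi(\theta\tau)_x|^2\,\delta_{x/L}(\rmd X)
\]
on $[0,\infty)\times\R^d$ converge to $\rme^{-\tau}\rmd\tau\int\mu_\psi(\rmd E)\,p_{D(E)\tau}(\rmd X)$ on all test functions $\rme^{-(n-1)\tau}f(X)$. By the Stone--Weierstrass theorem they converge weakly. The function $\rme^\tau\one(0<\tau\le1)f(X/\tau^{1/\beta})$ is bounded, and it is continuous almost everywhere for the limit measure. Integrating it and using the scaling of (\ref{eq:p}) yields (\ref{eq:main}). \qed

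\section{Moving front (proof of Proposition \ref{th:key})}\label{sec:front}

From now on $E$ and $U$ are fixed and $L$ is large. We allow $\eta$ to be either $L^{-\beta}/2$ or $L^{-\beta}/4$, and we allow any core radius with
\[
 \exp\sqrt{\ln L}\le r_0\le L^{1/(4d)}.
\]
Constants $c,C>0$ may depend on $d,\alpha,\lambda,E,U$ and may change from line to line. We write $a\lesssim b$ for $a\le Cb$, and $a\prec b$ for $a\le(\ln L)^Cb$. A quantity is {\em negligible\/} if it is $O(L^{-n})$ for all $n$, and such terms are omitted whenever they can be absorbed into the others. Note that $r_0^{-c}(\ln L)^C\to0$. In products, functions of $x$ are also read as diagonal matrices.

\subsection{Flow with a soft absorbing front}

We work on the torus $\Lambda=(\Z/10N\Z)^d$, $N=\lceil L^3\rceil$, and $|x|$ is the periodic distance to the origin. Set $\jp x=r_0\varrho(|x|/r_0)$ for $|x|\le N$. We continue $\jp x$ as a smooth nondecreasing function of $|x|$ which equals $2N$ for $|x|\ge3N$, with $|\nabla^j\jp x|\lesssim\jp x^{1-j}$. The following facts are the Ward identity and the Combes--Thomas estimate \cite{CT}.

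\begin{lemma}\label{th:ward}
Let $G=(H_0+W-\ci w)^{-1}$, where $W$ and $w$ are real functions and $\eta\le w\le1$. Then $G$ is symmetric, and
\begin{equation}\label{eq:ward}
 G^*wG=\im G,\qquad \sum_yw_y|G_{xy}|^2=\im G_{xx},\qquad \norm{\sqrt w\,G\sqrt w}\le1.
\end{equation}
If $w\ge a$ on the ball of radius $l$ around $x$, and $al\gtrsim(\ln L)^2$, then $G_{xy}$ is negligible for $y$ outside this ball.
\end{lemma}

\begin{proof}
The first equality is the resolvent identity, and it implies the other two statements in (\ref{eq:ward}). Conjugation by $\exp(ca\min(|\cdot-x|,l-1))$ changes $H_0$ by an operator of norm at most $a/2$ supported in the ball. The conjugated inverse is therefore bounded by $2/\eta$.
\end{proof}

Let $m=\int\rmd k\,(e(k)-E-\ci0)^{-1}$ and $\rho=\im m=\pi\cN(E)$. The local variance, damping rate and mean free path are
\begin{equation}
 \sigma_x=\lambda^2\jp x^{-2\alpha},\qquad \gamma_x=\eta+\rho\sigma_x,\qquad \ell_x=1/\gamma_x.
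\end{equation}
We write $\gamma(r)$ and $\ell(r)$ for the same expressions with $\jp x$ replaced by $r$. As $\jp x\lesssim L^3$ and $\eta\le L^{-1}$,
\begin{equation}\label{eq:small}
 \gamma_x\lesssim\jp x^{-c},\qquad \ell_x/\jp x\lesssim\jp x^{2\alpha-1}.
\end{equation}

The flow parameter is $s\in[0,s_{\rm f}]$, $s_{\rm f}=1+\ln2N$. Whenever $s$ is present, $r=\rme^s$ denotes the position of the front. Let $\Theta(\tau)=1$ for $\tau\le0$, $\Theta(\tau)=0$ for $\tau\ge1$, and $\Theta(\tau)=(L^{-3\tau}-L^{-3})/(1-L^{-3})$ in between. With independent Brownian motions $B_x$, define
\begin{gather}
 \sigma_x(s)=\sigma_x\Theta(s-\ln\jp x),\qquad b_x(s)=-\dot\sigma_x(s),\qquad w_x(s)=\eta+\rho\sigma_x(s),\\
 V_x(s)=\int_0^s\sqrt{b_x}\,\rmd B_x,\qquad G(s)=\bigl(H_0+V(s)-z-m\sigma(s)\bigr)^{-1}.
\end{gather}
Only the sites in the {\em active shell\/}
\[
 A_s=\{x:r/\rme\le\jp x\le r\}
\]
are changing. Inside the shell the potential is complete and $w=\eta$. Outside it there is no disorder yet and $w=\gamma$. The function $w(s)$ is nonincreasing in $s$, and
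\begin{equation}\label{eq:rate}
 0\le b\lesssim(\ln L)\,w\one_{A_s},\qquad |\nabla\ln w_x|\lesssim(\ln L)/\jp x.
\end{equation}
Lemma~\ref{th:ward} applies to $G(s)$ with the weight $w(s)$. In particular,
\begin{equation}\label{eq:local}
 G_{xu}(s)\text{ is negligible if }\jp u\le r\text{ and }\jp x\ge2r.
\end{equation}
Since $V_x(s_{\rm f})$ has variance $\sigma_x$, we may identify it with $\sqrt{\sigma_x}\,g_x$. As $\eta N\ge L$, the columns of $G(s_{\rm f})$ and of $R^{(r_0)}(z)$ indexed by the core are negligible for $|x|\ge N/2$, and by the resolvent identity they agree up to negligible errors. It thus suffices to prove Proposition~\ref{th:key} for $G(s_{\rm f})$.

Let $M=G(0)$, $h_u=G_{uu}-m$ and $T_{xy}=|G_{xy}|^2$. It\^o's formula gives
\begin{equation}\label{eq:ito}
 G(s)=M+\Gm(s)+\Gd(s),\qquad \Gm=-\int_0^sG\,\rmd V\,G,\qquad \Gd=\int_0^s\rmd s'\,G\,bh\,G.
\end{equation}
The quadratic variation of $\Gm_{xy}$ is $\int\rmd s'\,(TbT)_{xy}$, which never exceeds a fixed power of $L$. We apply the exponential martingale inequality to each dyadic range of this variation above $\exp(-(\ln L)^2)$. With high probability, for all $x,y,s$ and up to a negligible term,
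\begin{equation}\label{eq:mart}
 |\Gm_{xy}(s)|^2\prec\int_0^s\rmd s'\,(TbT)_{xy}.
\end{equation}
By (\ref{eq:local}), only times with $2\rme^{s'}\ge\max(\jp x,\jp y)$ matter in (\ref{eq:ito}) and (\ref{eq:mart}). If $\max(\jp x,\jp y)\ge r/\rme$, the integrals can therefore be restricted to $s'\ge s-2$.

\subsection{Comparison walk}

Let $\rho_x=\im M_{xx}$. By (\ref{eq:ward}),
\begin{equation}
 P_{xy}=\rho_x^{-1}|M_{xy}|^2\gamma_y
\end{equation}
is a Markov kernel. It is reversible for the weights $\rho_x\gamma_x$, and its Dirichlet form is
\begin{equation}
 \cE_0(f)=\frac12\sum_{x,y}\gamma_x\gamma_y|M_{xy}|^2(f_x-f_y)^2.
\end{equation}
We use the same symbol for a form and for its matrix, so that $(\cE_0f)_x=\rho_x\gamma_x(f-Pf)_x$.

\begin{lemma}[Single step]\label{th:step}
The following hold for some $c>0$.
\begin{enumerate}
\item $|M_{xx}-m|\lesssim\jp x^{-c}$ and $|M_{xy}|\lesssim(1+|x-y|)^{-c}$.
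\item For every $r$, the matrix $\sqrt{\gamma_x}\,M_{xy}^2\sqrt{\gamma_y}$, restricted to the sites with $r/3\le\jp x\le3r$, has norm $\lesssim r^{-c}$.
\item There is a function $a$ with $a=\pi\Phi(E)/(4\gamma)+O(1)$ and $\nabla a=\nabla(\pi\Phi(E)/(4\gamma))+O(\jp x^{-1})$ which has the following property. If $\varphi$ is a smooth function with $|\varphi|\lesssim1$, and $|\nabla^j\varphi|\le F_j$ within distance $\ell_x(\ln L)^2$ of $x$, then up to a negligible term
\begin{equation}\label{eq:gen}
 \bigl|(\cE_0\varphi)_x+\nabla\cdot(a\nabla\varphi)(x)\bigr|\prec\ell_x^2\bigl(F_3+F_2\jp x^{-1}+F_1\jp x^{-2}\bigr).
\end{equation}
\end{enumerate}
\end{lemma}

Given $s$, let the walk stop after each step with the probability $q_y=w_y(s)/\gamma_y$, where $y$ is the site reached. The law of the final site is
\begin{equation}
 P^\circ=\sum_{n\ge0}(P(1-q))^nPq,\qquad\text{and we set}\qquad T^\circ_{xy}(s)=\rho_xP^\circ_{xy}/w_y.
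\end{equation}
The matrix $T^\circ$ is symmetric, and its entries are nonnegative and nondecreasing in $s$. The function $y=P^\circ f$ is the unique solution of $y=P(qf+(1-q)y)$. Consequently, for every $\varphi$,
\begin{equation}\label{eq:dual}
 P^\circ\bigl(\varphi+(q^{-1}-1)(\varphi-P\varphi)\bigr)=P\varphi.
\end{equation}

The next Proposition says that $T^\circ$ approximates $T$ in operator norm.

\begin{proposition}[Control of the flow]\label{th:flow}
There is $\kappa>0$, independent of $r_0$, such that with high probability, for all $s,x,y$,
\begin{gather}
 |G_{xy}(s)-M_{xy}|\le\max(\jp x,\jp y)^{-2\kappa},\label{eq:entry}\\
 \norm{\sqrt w\,(T-T^\circ)\sqrt w}\lesssim r_0^{-\kappa}.\label{eq:op}
\end{gather}
\end{proposition}

An operator norm bound allows exceptional rows, and the wave coming from the core could be concentrated on them. The following Lemma shows that the comparison walk, from any starting point, seldom stops at such rows.

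\begin{lemma}[Averaging]\label{th:avg}
Let $r\ge L^{1/(3d)}$, and let $K$ be a fixed positive power of $L$ with $K^{10}\le r^{1-2\alpha}$. Set $\delta=K^{-3d}$ and $A'_s=\{x\in A_s:w_x\le K^{-3}\gamma(r)\}$. Suppose that $\Delta$ is a symmetric matrix such that $T^\circ+\Delta$ has nonnegative entries, and
\begin{equation}\label{eq:avghyp}
 \norm{\sqrt w\,\Delta\sqrt w}\le\delta,\qquad \Bigl|\sum_y\Delta_{xy}w_y\Bigr|\le\delta\quad\text{for }x\in A_s.
\end{equation}
Then for every function $v$,
\begin{equation}
 \bigl\Vert T^\circ w\one_{A'_s}|\Delta wv|\bigr\Vert_\infty\prec K^{-1}\norm v_\infty.
\end{equation}
\end{lemma}

These three results will be proved in Sections~\ref{sec:walk} and \ref{sec:flow}. We first show how they imply Proposition~\ref{th:key}.

\subsection{Waves emitted from the core}

Let $r_0=\exp\sqrt{\ln L}$ and $\eta=L^{-\beta}/2$, and let $y,y'$ be in the core. All statements in this subsection hold with high probability. The bound (\ref{eq:key1}) follows from (\ref{eq:entry}) and Lemma~\ref{th:step}. The same estimates show that all entries of $G$ are bounded, and that
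\begin{equation}\label{eq:shell}
 |h_u|+|G_{uy}|\lesssim L^{-c}\qquad\text{for }u\in A_s,\ r\ge L^{1/(3d)}.
\end{equation}
Let $s_{\rm i}$ be the time at which $r=L^{1/(2d)}$. By (\ref{eq:local}),
\begin{equation}\label{eq:start}
 \eta\norm{G(s_{\rm i})\delta_y}^2\lesssim\eta L^{1/2}\le L^{-1/2}.
\end{equation}
The same is true for the flow with $\eta/2$ and the same Brownian motions. By the resolvent identity, the $yy'$-entries of the two flows differ by $O(L^{-1/2})$ at time $s_{\rm i}$. After that time each of them changes by $O(L^{-c})$, by (\ref{eq:ward}), (\ref{eq:ito}), (\ref{eq:shell}) and the exponential martingale inequality. This proves (\ref{eq:key2}). The proof of (\ref{eq:key3}) takes three steps.

\paragraph{A larger core.}
The error $r_0^{-\kappa}$ in (\ref{eq:op}) is too large for our purpose. We therefore run a second flow $G'$ with the same Brownian motions and the core radius $r_1=L^{\kappa_1}$, where $\kappa_1\le1/(4d)$ is small. For the rest of this section, $\jp x$, $\gamma$, $\rho_x$, $P$ and $T^\circ$ refer to the core radius $r_1$, while $G$ and $T$ still refer to $r_0$.

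Let $r\ge L^{1/(3d)}$. The two flows then have the same $w$, $b$ and $A_s$, and $\max w\lesssim L^{-c_1}$ for some $c_1>0$. The rank of $G-G'$ is $O(r_1^d)$, so by (\ref{eq:ward}) the Hilbert--Schmidt norm of $\sqrt w(G-G')\sqrt w$ is $O(r_1^{d/2})$. Split $\sqrt w(T-T')\sqrt w$ according to whether $|x-x'|\le L^{c_1/(2d)}$ for the entry $xx'$. The near part has norm $O(L^{-c_1/2})$ by the Schur test. In the far part, $|G_{xx'}|+|G'_{xx'}|\lesssim L^{-c_2}$ with $c_2>0$ independent of $\kappa_1$, and so its Hilbert--Schmidt norm is $O(r_1^{d/2}L^{-c_2})$. We choose $\kappa_1\le c_2/d$ and apply (\ref{eq:op}) to $T'$. For
\[
 \Delta(s)=T(s)-T^\circ(s)
\]
this gives $\norm{\sqrt w\Delta\sqrt w}\lesssim L^{-c}$. Also $\sum_u\Delta_{xu}w_u=\im G_{xx}-\rho_x=O(L^{-c})$ on $A_s$. Thus there is a fixed power $K$ of $L$ for which the hypotheses of Lemma~\ref{th:avg} hold whenever $r\ge L^{1/(3d)}$.

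\paragraph{The wave avoids the exceptional rows.}
Let $\nu_s(x)=b_x(s)|G_{xy}(s)|^2$. This measure has mass $\prec1$. We claim that for all $s\ge s_{\rm i}$ and all $f$,
\begin{equation}\label{eq:avoid}
 \sum_x\nu_s(x)\,|(\Delta wf)_x|\lesssim L^{-c}\norm f_\infty.
\end{equation}
By Lemma~\ref{th:ward} and (\ref{eq:rate}), $\nu_s$ is negligible outside $A'_s$. On $A_s$ the entry $G_{xy}(0)$ is negligible, and (\ref{eq:ward}) and (\ref{eq:shell}) give $\norm{\sqrt w\one_{A_s}\Gd\delta_y}\lesssim L^{-c}$. Hence (\ref{eq:ito}) and (\ref{eq:mart}) imply, for all $v\ge0$,
\begin{equation}\label{eq:back}
 \jp{\nu_s,v}\prec\sup_{s-2\le s'\le s}\bigl\langle\nu_{s'},T(s')w(s)\one_{A'_s}v\bigr\rangle+L^{-c}\norm v_\infty.
\end{equation}
We iterate this inequality a fixed number $k$ of times. Let $\norm f_\infty=1$ and consider times $s=s_0\ge s_1\ge\dots\ge s_k$ with gaps at most $2$. An index $j$ will denote evaluation at $s_j$, and $\one_j$ is the indicator function of $A'_{s_j}$. It suffices to bound $\norm{v_k}_\infty$, where
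\[
 v_0=|\Delta_0w_0f|,\qquad v_j=T_jw_{j-1}\one_{j-1}v_{j-1}.
\]
Write $v_j=v'_j+v''_j$, with $v_0'=0$ and
\[
 v''_j=\Delta_jw_{j-1}\one_{j-1}v''_{j-1},\qquad
 v'_j=T_jw_{j-1}\one_{j-1}v'_{j-1}+T^\circ_jw_{j-1}\one_{j-1}v''_{j-1}.
\]
Since $w_{j-1}\le w_j$, the operators $T_jw_{j-1}$ and $T^\circ_jw_{j-1}$ are bounded on $\ell^\infty$, and each $|v''_j|$ is of the form $|\Delta_jw_jv|$ with $\norm v_\infty\lesssim1$. Entrywise $T^\circ_j\le T^\circ_{j-1}$. Lemma~\ref{th:avg}, applied at time $s_{j-1}$, thus bounds the last term of $v'_j$, and by induction $\norm{v'_k}_\infty\prec K^{-1}$. On the other hand,
\[
 \norm{\sqrt{w_j}\,v_j''}\le\delta\,\norm{\sqrt{w_{j-1}}\,v''_{j-1}}.
\]
It follows that $\norm{v''_k}_\infty\le\delta^k(|\Lambda|/\eta)^{1/2}\le L^{-1}$ for a sufficiently large fixed $k$. This proves (\ref{eq:avoid}).

\paragraph{An almost conserved quantity.}
Define $\varphi_x=U(x/L)-U(0)$ for $|x|\ge2r_1$, and $\varphi_x=A(\jp x/L)^\beta$ for $|x|\le2r_1$, where $A$ is the constant belonging to $U$. This function is smooth, it is constant for $|x|\ge CL$, and $|\nabla^j\varphi|\lesssim\eta\jp x^{\beta-j}$. Let $\xi=\gamma(\varphi-P\varphi)$. By (\ref{eq:gen}), $|\xi|\prec\eta$, and $\xi$ is negligible for $|x|\ge2CL$. Hence $\norm{\varphi-P\varphi}_\infty\prec\eta L^{2\alpha}\le L^{4\alpha-2}$. For $2r_1\le|x|\le2CL$ we have $\eta/\sigma_x\lesssim L^{4\alpha-2}$, and (\ref{eq:gen}) gives
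\begin{equation}\label{eq:xi}
 \xi_x=-\frac{\pi\Phi(E)}{4\rho^2\lambda^2}\,L^{-\beta}(\cL U)(x/L)+O(\eta L^{-c})
 =-\eta D(E)(\cL U)(x/L)+O(\eta L^{-c}).
\end{equation}

Set $F(s)=w(s)\varphi+\xi$, so that $|F|\prec w$, and consider $W=G^*FG$. By It\^o's formula,
\begin{align}
 \rmd W_{yy'}={}&\sum_ub_u\overline{G_{uy}}\,G_{uy'}\,(TF-\rho\varphi)_u\,\rmd s\nonumber\\
 &+\sum_uW_{yu}G_{uy'}(b_uh_u\rmd s-\rmd V_u)+\sum_u\overline{G_{uy}}\,W_{uy'}(b_u\bar h_u\rmd s-\rmd V_u).\label{eq:dW}
\end{align}
By (\ref{eq:ward}), $\norm{\sqrt w\,W\delta_y}\prec1$. Together with (\ref{eq:shell}), this shows that the drift and the quadratic variation of the second line are $O(L^{-c})$ on $[s_{\rm i},s_{\rm f}]$. For the first line we use (\ref{eq:dual}), which gives $P^\circ(F/w)=\varphi+O(\norm{\varphi-P\varphi}_\infty)$. Therefore $TF-\rho\varphi=\Delta F+O(L^{-c})$ on $A_s$. By (\ref{eq:avoid}) and the Schwarz inequality, the first line is $O(L^{-c})\,\rmd s$ as well.

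At the initial time, (\ref{eq:local}) and (\ref{eq:start}) yield $|W_{yy'}(s_{\rm i})|\prec L^{-1/2}$, because $|\varphi|\lesssim L^{-1/2}$ for $|x|\le2L^{1/(2d)}$. Hence $W_{yy'}(s_{\rm f})=O(L^{-c})$. At the final time $F=\eta\varphi+\xi$. The sites $|x|\le2r_1$ contribute $\prec\eta r_1^d$, and for the others we insert (\ref{eq:xi}) and use (\ref{eq:ward}). The result is (\ref{eq:key3}). \qed

\section{Estimates for the comparison walk}\label{sec:walk}

\subsection{A single step (proof of Lemma \ref{th:step})}

Let $\zeta_x=z+m\sigma_x$. Then $M=(H_0-\zeta)^{-1}$, $\im\zeta_x=\gamma_x$ and $|\zeta_x-E|\lesssim\gamma_x$. For a constant $\zeta$, let $M_\zeta(n)$ be the Green function of $H_0$ on $\Z^d$. It is estimated in Lemma~\ref{th:free}, and for $\im\zeta\ge\eta$ its periodization to $\Lambda$ causes only negligible errors. By Lemma~\ref{th:ward}, both $M_{xy}$ and $M_{\zeta_x}(y-x)$ are negligible for $|x-y|>\ell_x(\ln L)^2$.

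Put $\epsilon=\ell_x/\jp x$. If $|x_0-x|\prec\ell_x$ and $M^0=(H_0-\zeta_{x_0})^{-1}$, then $M-M^0=M(\zeta-\zeta_{x_0})M^0$, and $|\zeta-\zeta_{x_0}|\prec\epsilon\gamma$ wherever $M^0\delta_x$ is not negligible. Thus (\ref{eq:ward}) gives
\begin{equation}\label{eq:freeze}
 \norm{\sqrt\gamma\,(M-M^0)\delta_x}\prec\epsilon,\qquad |M_{yx}-M^0_{yx}|\prec\epsilon\,(\im M_{yy})^{1/2}.
\end{equation}
The case $y=x$ shows that $M_{xx}$ is bounded. Item 1 now follows from (\ref{eq:small}) and (\ref{eq:A1}).

For item 2, cut the annulus into cubes of side comparable to $\ell(r)(\ln L)^2$. Up to negligible terms, each cube is coupled to a bounded number of others. By (\ref{eq:freeze}) and the Schur test, each of these blocks differs by $\prec\epsilon$ in norm from a block of the convolution with $\gamma_{x_0}M_{\zeta_{x_0}}(n)^2$. That convolution is bounded by (\ref{eq:A2}).

For item 3 we take $x_0=x$ and expand to one more order. Since
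\[
 \sum_{n'}M_\zeta(n-n')\,n'\,M_\zeta(n')=\frac n2\,\partial_\zeta M_\zeta(n),
\]
we obtain $M_{x+n,x}=(1+\frac12n\cdot\nabla_x)M_{\zeta_x}(n)$, with an error whose $\gamma$-weighted $\ell^2$-norm is $\prec\epsilon^2$. In terms of $k_x(n)=\gamma_x^2|M_{\zeta_x}(n)|^2$, this implies
\[
 \sum_n\Bigl|\gamma_x\gamma_{x+n}|M_{x+n,x}|^2-k_x(n)-\tfrac12n\cdot\nabla_xk_x(n)\Bigr|\prec\gamma_x\epsilon^2.
\]
We insert this into $\cE_0\varphi$ and expand $\varphi$ to second order. The kernel $k_x$ has cubic symmetry, so the main terms add up to $-\nabla\cdot(a\nabla\varphi)$ with $a(x)=\frac12\sum_nn_1^2k_x(n)$. The remainders are bounded as in (\ref{eq:gen}). By (\ref{eq:A4}), $a=\Omega(\zeta_x)/(2\gamma_x)$, which has the stated asymptotics. \qed

\subsection{Poincar\'e inequality and occupation times}

\begin{lemma}\label{th:poincare}
There is $C_0$ such that, with $\ell'_x=\ell_x(\ln L)^{-C_0}$, the following hold for every real $f$.
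\begin{enumerate}
\item There is a function $\vartheta\ge0$ with $\sum\gamma\vartheta^2\prec\cE_0(f)$ such that $|f_x-f_y|\le\vartheta_x+\vartheta_y$ whenever $|x-y|\le\ell'_x$.
\item One can write $f=\bar f+f'+f''$, where $\bar f$ is constant, $\sum\gamma f'^2\prec\cE_0(f)$, and
\begin{equation}\label{eq:sob}
 \sum_{x\in S}f_x''^2\prec\gamma(r)|S|^{2/d}\,\cE_0(f)\qquad\text{for all $r$ and all }S\subset\{\jp x\ge r\}.
\end{equation}
\item For the same $r$ and $S$,
\begin{equation}\label{eq:cap}
 \sum_{x\in S}\gamma_xf_x^2\prec\bigl(1+\gamma(r)^2|S|^{2/d}\bigr)\bigl(\cE_0(f)+\eta\norm f^2\bigr).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=\lceil(\ln L)^2\rceil$ and $Q=((1+P)/2)^n$. Fix $x$, and let $p$ be the average of $\delta_0$ and of the probability distribution proportional to $|M_{\zeta_x}|^2$. By (\ref{eq:freeze}), for $|y-x|\le\ell_x$ the row $Q_{y\cdot}$ differs from $p^{*n}(\cdot-y)$ by $\prec\epsilon$ in $\ell^1$. By (\ref{eq:A3}), $0\le\hat p(k)\le1-c\min(1,\ell_x^2|k|^2)$. Up to negligible mass, $p^{*n}$ lives on $\prec\ell_x^d$ sites. The Schwarz inequality and Plancherel's theorem thus give
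\[
 \norm{p^{*n}(\cdot-x)-p^{*n}(\cdot-y)}_1\prec\ell_x^{d/2}|x-y|\Bigl(\int\rmd k\,|k|^2\hat p(k)^{2n}\Bigr)^{1/2}\prec\frac{|x-y|}{\ell_x}.
\]
For large $C_0$ and $|x-y|\le\ell_x'$ it follows that $\sum_u\min(Q_{xu},Q_{yu})\ge1/2$. Then $|f_x-f_y|\le\vartheta_x+\vartheta_y$ for $\vartheta_x^2=4\sum_uQ_{xu}(f_x-f_u)^2$. The spectral theorem gives $\sum_x\rho_x\gamma_x\vartheta_x^2\le4n\,\cE_0(f)$, which proves item 1.

Let $v_x$ be the average of $f$ with weights proportional to $(\ell_x'/8-|y-x|)_+$, and let $\bar\vartheta_x$ be the average of $\vartheta$ over the ball of radius $\ell'_x/4$ around $x$. By item 1, $|f_x-v_x|\lesssim\vartheta_x+\bar\vartheta_x$ and $|\nabla v_x|\lesssim\bar\vartheta_x/\ell_x'$, where $\nabla$ is now the lattice gradient. Hence
\begin{equation}\label{eq:smooth}
 \sum\gamma(f-v)^2+\sum\ell\,|\nabla v|^2\prec\cE_0(f).
\end{equation}
Let $\bar f$ be the mean of $v$ over the cube $S_0=\{|x_j|\ge4N\text{ for all }j\}$, and set $f'=f-v$ and $f''=v-\bar f$. For $r>r_0$, the set $\{\jp x\ge r\}$ is covered by the $d$ sets $\{|x_j|\ge cr\}$. On the torus these are boxes with sides comparable to $N$. They contain $S_0$, and $\ell\gtrsim\ell(r)$ on them. For $r\le r_0$ we use the whole torus instead. On each box we apply the Sobolev--Poincar\'e inequality, with the exponent $2d/(d-2)$ if $d\ge3$ and with the exponent $\ln L$ if $d=2$. H\"older's inequality and (\ref{eq:smooth}) then yield (\ref{eq:sob}).

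Finally, item 2 with $S=S_0$ gives $N^d\bar f^2\prec\norm f^2+(\ell(N)+\gamma(N)N^2)\cE_0(f)$. As $\ell(N)\le1/\eta\le\gamma(N)N^2$, this implies $\bar f^2\prec\gamma(N)N^{2-d}(\cE_0(f)+\eta\norm f^2)$. Adding the contributions of $\bar f$, $f'$ and $f''$ proves (\ref{eq:cap}).
\end{proof}

\begin{lemma}[Occupation times]\label{th:occ}
Let $0\le a\le1$ be supported in $\{\jp x\ge r/10\}$. Then
\begin{equation}\label{eq:occ}
 \norm{T^\circ\gamma a}_\infty\prec1+\gamma(r)^2\norm a_1^{2/d}.
\end{equation}
If $a$ is supported in $A_s$ and $\sum wa\lesssim1$, then
\begin{equation}\label{eq:return}
 \norm{T^\circ wa}_\infty\lesssim r^{-c}.
\end{equation}
\end{lemma}

\begin{proof}
Let $y$ solve $(1+\eta/\gamma)y=a+Py$. Since $1-q\le(1+\eta/\gamma)^{-1}$, a comparison of the two Neumann series gives $T^\circ\gamma a\lesssim Py$. We bound $y$ by the truncation method of Stampacchia \cite{Sta}. For $k\ge0$ let
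\[
 f=(y-k)_+,\qquad \mu(k)=\sum_{x:\,y_x>k}\gamma_xa_x,\qquad I=\cE_0(f)+\eta\norm f^2.
\]
Testing the equation with $\rho_x\gamma_xf_x$ gives $I\lesssim\sum\gamma af$. The sum $\sum\gamma af^2$ is at most the sum of the $\lceil\norm a_1\rceil$ largest values of $\gamma f^2$ on the support of $a$. So (\ref{eq:cap}) gives $\sum\gamma af^2\le BI$, where $B\ge1$ is the right hand side of (\ref{eq:occ}) times a power of $\ln L$. By the Schwarz inequality,
\[
 I\lesssim B\mu(k),\qquad \sum\gamma af^2\lesssim B^2\mu(k).
\]
The second bound implies $\mu(k+CB)\le\mu(k)/2$. After $(\ln L)^2$ such steps $\mu(k)$ is negligible, and by the first bound so is $f$. This proves (\ref{eq:occ}).

For (\ref{eq:return}), let $a'_x=\sum_y|M_{xy}|^2w_ya_y$. Splitting this sum at $|x-y|=\ell(r)^{1/(2d)}$ and using Lemma~\ref{th:step}, we find $a'\lesssim\gamma(r)^{c}$ for some $c\le1$. Also $\sum\gamma a'\lesssim1$, and $a'$ is negligible outside $\{r/10\le\jp x\le2r\}$. Separating the last step of the walk gives $T^\circ wa\lesssim a'+T^\circ\gamma a'$. We apply (\ref{eq:occ}) to $a'/(C\gamma(r)^c)$, whose $\ell^1$-norm is $O(\gamma(r)^{-2})$. Since $d\ge2$, the result is $T^\circ\gamma a'\prec\gamma(r)^c$.
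\end{proof}

\subsection{Averaging (proof of Lemma \ref{th:avg})}

We may assume $\norm v_\infty=1$, and we abbreviate $\ell=\ell(r)$. Let $a=|\Delta wv|$. Since $|\Delta|\le2T^\circ+\Delta$ entrywise, $a\lesssim1$ on $A_s$. By (\ref{eq:occ}), $T^\circ\one_{A_s}\prec r^2/\ell$. The sites with $w_x<\ell/(Kr^2)$ therefore contribute $\prec K^{-1}$.

Let $Z$ be the rest of $A'_s$, and let $y=P^\circ\one_Za$. Then $y=P\tilde y$ with $\tilde y=q\one_Za+(1-q)y$. As $q>0$, a positive maximum of $\tilde y$ can only be attained in $Z$, and there $q\lesssim K^{-3}$. It is thus enough to prove $y_{x_0}\prec K^{-1}$ for $x_0\in Z$.

Let $w_*=w_{x_0}$, and let $l=(\ell/w_*)^{1/2}$ be the local diffusion length. Note that $l\ge\ell$. We claim that there is a cut-off $0\le\chi\le1$ with
\begin{equation}\label{eq:chi}
 \chi_{x_0}=1,\qquad |{\rm supp}\,\chi|\prec(Kl)^d,\qquad w\lesssim K^2w_*\text{ on }{\rm supp}\,\chi,\qquad |\cE_0\chi|\prec w/K.
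\end{equation}
If $Kl\le r/\ln L$, we take a smooth bump of radius $Kl$ around $x_0$. By (\ref{eq:rate}), $w$ is comparable to $w_*$ within distance $\ell(\ln L)^3$ of its support. There (\ref{eq:gen}) gives $|\cE_0\chi|\prec\ell/(Kl)^2=w_*/K^2$, and elsewhere $\cE_0\chi$ is negligible.

If $Kl>r/\ln L$, then $\eta\le w_*\prec K^2\ell/r^2$. This forces $r\prec L^{5/4}$, so that $r<N$, and it also shows that $K^2w_*$ is much smaller than $\gamma(r)$. For $\jp x\le r$ the function $w$ is nondecreasing in $\jp x$, and it reaches $\gamma(r)$ at $\jp x=r$. Hence it takes the value $K^2w_*$ at some radius $r'\in[\jp{x_0},r]$. We take $\chi$ radial, equal to one up to $r'$ and to zero from $r'(1+1/\ln L)$ on. Near the transition zone $w$ is comparable to $K^2w_*$, while $|\cE_0\chi|\prec\ell/r^2\le Kw_*$. This proves (\ref{eq:chi}) in both cases.

By (\ref{eq:dual}) and (\ref{eq:chi}), $|P^\circ\chi-\chi|\prec K^{-1}$ everywhere. Split $v=\chi v+(1-\chi)v$, and set $a'=|\Delta w\chi v|+|\Delta w\chi|$. Using $|\Delta|\le2T^\circ+\Delta$ and (\ref{eq:avghyp}), we get on $A_s$
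\[
 a\le a'+2T^\circ w(1-\chi)+\delta,\qquad\text{and hence}\qquad a\prec\chi\min(a',1)+(1-\chi)+K^{-1}.
\]
The last two terms contribute $\prec K^{-1}$ to $y_{x_0}$. For the first one, (\ref{eq:avghyp}) gives
\[
 \sum w\chi a'\le2\delta\sum w\chi^2\prec\delta K^2w_*(Kl)^d.
\]
We apply (\ref{eq:occ}) to $w\one_Z\chi\min(a',1)/(CK^2w_*)$. The contribution of this term is then
\[
 \prec K^2w_*\ell\bigl(1+\ell^{-2}\delta^{2/d}K^2l^2\bigr)=K^2w_*\ell+K^4\delta^{2/d}\le2K^{-1},
\]
and the Lemma is proved. \qed

\section{Control of the flow (proof of Proposition \ref{th:flow})}\label{sec:flow}

\subsection{The stopping time}

We will follow the matrix $S_{xy}=G_{xy}^2$ and the two Dirichlet forms
\[
 \cE(f)=\frac12\sum_{x,y}w_xw_yT_{xy}(f_x-f_y)^2,\qquad
 \cE^\circ(f)=\frac12\sum_{x,y}w_xw_yT^\circ_{xy}(f_x-f_y)^2.
\]
The second form has the variational description
\begin{equation}\label{eq:var}
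 \cE^\circ(f)=\min_v\Bigl(\cE_0(v)+\sum_xk_x(f_x-v_x)^2\Bigr),\qquad
 \frac1{k_x}=\frac1{\rho_x}\Bigl(\frac1{w_x}-\frac1{\gamma_x}\Bigr),
\end{equation}
where $v_x=f_x$ if $k_x=\infty$. Indeed, the Euler equation is $v=qf+(1-q)Pv$. Hence $Pv=P^\circ f$ and $(\cE_0v)_x=\rho_xw_x(f-P^\circ f)_x=(\cE^\circ f)_x$. It also follows that $\cE^\circ=(1+\cE_0k^{-1})^{-1}\cE_0$, and therefore
\begin{equation}\label{eq:ric0}
 \frac{\rmd}{\rmd s}\cE^\circ=-\cE^\circ\sB^\circ\cE^\circ,\qquad \sB^\circ_x=\frac{\rho}{\rho_x}\sB_x,\qquad \sB=\frac b{w^2}.
\end{equation}
By Lemma~\ref{th:poincare}, the kernel of $\cE^\circ$ consists of the constants. All inverses below are taken on their orthogonal complement.

Let $Q(s)$ be the restriction of $\sqrt w\,S\sqrt w$ to $\{r/\rme\le\jp x\le3r\}$. We choose $\kappa>0$ small compared with all the exponents $c$ which result below from deterministic estimates. Nothing changes before $s=\ln r_0$, so we start there. Let $s_*$ be the infimum of the times at which one of the following fails, or $s_*=s_{\rm f}$ if there is no such time:
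\begin{itemize}
\item[(B1)] $|G_{xy}-M_{xy}|\le\max(\jp x,\jp y)^{-2\kappa}$ for all $x,y$,
\item[(B2)] $\norm Q\le r^{-\kappa}$,
\item[(B3)] $|\cE(f)-\cE^\circ(f)|\le r_0^{-\kappa}\cE^\circ(f)$ for all $f$.
\end{itemize}
They hold initially by Lemma~\ref{th:step}. We will show that, with high probability, on $[\ln r_0,s_*]$ all three hold with $\kappa$ replaced by $2\kappa$ and with $\le$ replaced by $\prec$. These are strict improvements. The processes are continuous, and no new site enters the closed annulus defining $Q$ immediately after a given time. Hence $s_*=s_{\rm f}$. This proves the Proposition: (B1) is (\ref{eq:entry}), and (\ref{eq:op}) follows from (B1), (B3), the bound $\cE^\circ\lesssim w$ and the identity
\[
 w(T-T^\circ)w={\rm diag}\bigl(w_x\im(G-M)_{xx}\bigr)-(\cE-\cE^\circ).
\]

In the rest of the section $s\le s_*$, so that (\ref{eq:op}) is available. We write $\hat G=\sqrt w\,G\sqrt w$. By (B1), the entries of $G$ and the sums in (\ref{eq:ward}) are bounded, and $|h|\lesssim r^{-2\kappa}$ on $A_s$. For $u\in A_s$, let $O_u$ be the ball of radius $\ell(r)^{1/(2d)}$ around $u$. Then
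\begin{equation}\label{eq:near}
 \sum_{x\in O_u}\gamma_x\lesssim r^{-4\kappa},\qquad \norm{\hat G\one_{O_u}}\lesssim r^{-2\kappa},\qquad |G_{xu}|\lesssim r^{-2\kappa}\quad\text{for }x\notin O_u,
\end{equation}
where the second bound is obtained from the Hilbert--Schmidt norm.

We also need the matrix version of the exponential inequality, see \cite{BGM}. If $X=\int\sum_uX_u\,\rmd B_u$ is an $n\times n$ matrix martingale with $\int\rmd s\,(\norm{\sum_uX_uX_u^*}+\norm{\sum_uX_u^*X_u})\le v^2$, then
\begin{equation}\label{eq:matrix}
 {\mathbb P}\bigl(\sup_s\norm{X(s)}>av\bigr)\le4n\,\rme^{-a^2/2}.
\end{equation}
For Hermitian $X$ this holds because $\exp(-\frac12t^2\int\norm{\sum_uX_u^2})\,{\rm Tr}\,\rme^{tX}$ is a supermartingale, and the general case follows by Hermitian dilation. We will apply it to martingales stopped at $s_*$, with weights frozen at the grid points $s_j=\ln r_0+j/\ln L$. By (\ref{eq:rate}) and (\ref{eq:ric0}), $w$ and $\cE^\circ$ are nonincreasing in $s$ and lose at most a bounded factor between consecutive grid points.

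\subsection{Entries of the resolvent}

Let $\norm f_s^2=\sum_{y\in A_s}w_y(s)|f_y|^2$ and $J(s)=\max_x\norm{T_{x\cdot}(s)}_s$. We estimate the three contributions to $J$ which come from (\ref{eq:ito}).

Splitting the sum at $|x-y|=\ell(r)^{1/(2d)}$ gives $\norm{\,|M_{x\cdot}|^2}_s\lesssim r^{-c}$. By (\ref{eq:ward}), both $\norm{\Gd_{x\cdot}}_s$ and $\max_{y\in A_s}|\Gd_{xy}|$ are $\prec r^{-2\kappa}$, so that $\norm{\,|\Gd_{x\cdot}|^2}_s\prec r^{-4\kappa}$. By (\ref{eq:mart}), the martingale part is controlled by $\norm{\sqrt w\,TbT\delta_x}$ at the times $s'\in[s-2,s]$. Replacing the first factor $T$ by $T^\circ$ produces an error $\prec r_0^{-\kappa}J(s')$. The nonnegative function $T^\circ bT\delta_x$ has $w$-weighted sum $\prec1$, and its supremum is $\prec r^{-c}$ by (\ref{eq:return}). Altogether,
\[
 J(s)\prec r^{-4\kappa}+r_0^{-\kappa}\sup_{s-2\le s'\le s}J(s').
\]
We multiply by $r^{4\kappa}$, take the supremum over $s\le s_*$, and absorb the last term. Since $(TbT)_{xy}\prec J^2$, we obtain
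\begin{equation}\label{eq:J}
 J(s)\prec r^{-4\kappa},\qquad |\Gm_{xy}(s)|\prec\max(\jp x,\jp y)^{-4\kappa}.
\end{equation}

On the diagonal, (\ref{eq:ito}) reads
\[
 h=h^0+\cK h,\qquad (\cK f)(s)=\int_0^s\rmd s'\,S(s')b(s')f(s'),
\]
where $h^0_x=M_{xx}-m+\Gm_{xx}$ satisfies $|h_x^0|\prec\jp x^{-4\kappa}$. By (\ref{eq:ward}) and (\ref{eq:local}), a bound of this form is preserved by $\cK$. On the other hand, (B2) and (\ref{eq:local}) show that for polynomially bounded $f$, up to a negligible term,
\[
 \norm{(\cK f)(s)}_s\prec r^{-\kappa}\sup_{s-2\le s'\le s}\norm{f(s')}_{s'}.
\]
Trivially $\norm h_s\lesssim r^{d/2}$. For the fixed integer $n=\lceil(d/2+1)/\kappa\rceil$ we thus have $\norm{\cK^nh}_s\prec r^{-1}$. The Schwarz inequality, $J\lesssim1$ and (\ref{eq:local}) then give $|(\cK^{n+1}h)_x|\prec\jp x^{-1}$. From
\[
 h=\sum_{j=0}^n\cK^jh^0+\cK^{n+1}h
\]
we conclude that $|h_x|\prec\jp x^{-4\kappa}$. Inserting this into $\Gd$, and using (\ref{eq:ward}) and (\ref{eq:local}) once more, gives $|\Gd_{xy}|\prec\max(\jp x,\jp y)^{-4\kappa}$. With (\ref{eq:J}), this is the improvement of (B1).

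\subsection{Squares of the entries}

Let $\sG_u$ be the diagonal matrix with entries $G_{xu}$. It\^o's formula gives
\begin{equation}\label{eq:dS}
 \rmd S=SbS\,\rmd s+2\sum_u\sG_uG\,\sG_u\,(b_uh_u\rmd s-\rmd V_u).
\end{equation}
By (\ref{eq:ward}) and (\ref{eq:near}),
\begin{equation}\label{eq:Gu}
 \Bigl\Vert\sum_ub_u\sG_u\sG_u^*\Bigr\Vert\prec1,\qquad \norm{\hat G\,\sG_u}\lesssim r^{-2\kappa}\quad\text{for }u\in A_s.
\end{equation}
We integrate (\ref{eq:dS}) up to $s$ and multiply on both sides by the weight which defines $Q(s)$. Only times $s'\ge s-2$ contribute, and $w(s)\le w(s')$. The initial value is $O(r^{-c})$ by Lemma~\ref{th:step}. The quadratic term is $\prec r^{-2\kappa}$ by (B2), since sites with $\jp x>3\rme^{s'}$ are negligibly coupled to $A_{s'}$. The term containing $h$ is $\prec r^{-2\kappa}$ by the first bound in (\ref{eq:Gu}) and $\norm{\hat G}\le1$.

In the martingale term, for $s\in[s_j,s_{j+1}]$, we may enlarge the weight to $\omega=\sqrt{w(s_j)}\,\one(\jp x\ge\rme^{s_j-1})$. The integrands $X_u=\sqrt{b_u}\,\sG_u\omega G\omega\,\sG_u$ are symmetric matrices, and $X_uX_u^*\lesssim b_u\norm{\hat G\,\sG_u}^2\,\sG_u\sG_u^*$. By (\ref{eq:Gu}) and (\ref{eq:matrix}), this term is also $\prec r^{-2\kappa}$, with high probability for all $j$. This improves (B2).

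\subsection{The Dirichlet form}

For real $f,g$ define
\begin{gather*}
 \cD_u(f,g)=\frac12\sum_{x,y}w_xw_yG_{xu}G_{uy}\overline{G_{xy}}\,(f_x-f_y)(g_x-g_y),\\
 \Gamma_u(f)=\sum_xw_xT_{xu}(f_x-f_u)^2.
\end{gather*}
Then $\partial\cE/\partial V_u=-2\,\re\cD_u$, and $\sum_ub_u\Gamma_u(f)\prec\cE(f)$. The symmetry in $x,y$ and the identity $G^*wG=\im G$ give, for any constant $\bar g$,
\begin{gather}
 \cD_u(f,g)=\sum_x\sqrt{w_x}\,G_{xu}(g_x-\bar g)\,\xi^u_x,\label{eq:Du}\\
 \xi^u=\sqrt w\,(f-f_u)\,(\im G)\delta_u-\hat G^*\sqrt w\,(f-f_u)\,G\delta_u.\nonumber
\end{gather}
By (\ref{eq:ward}) and (\ref{eq:near}),
\begin{equation}\label{eq:xiu}
 \norm{\xi^u}^2\le4\Gamma_u(f),\qquad
 \norm{\one_{O_u}\xi^u}^2\lesssim\sum_{x\in O_u}w_x(f_x-f_u)^2+r^{-4\kappa}\Gamma_u(f).
\end{equation}
In particular, $|\cD_u(f,f)|\le2\Gamma_u(f)$.

We first compute the drift. Let ${\mathsf C}=wTw$ be the matrix of conductances. Apart from the terms coming from $\Gd$, its drift is
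\[
 wTbTw-\rho(bTw+wTb)=({\mathsf C}-\rho w)\sB({\mathsf C}-\rho w)-\rho^2b,
\]
and ${\mathsf C}-\rho w=-\cE+w\,\im h$. For $x\ne y$ this drift thus equals
\[
 (\cE\sB\cE)_{xy}+{\mathsf C}_{xy}\Bigl(\frac{b_x}{w_x}\im h_x+\frac{b_y}{w_y}\im h_y\Bigr).
\]
Both $\cE$ and $\cE\sB\cE$ have zero row sums, so the first term contributes $-\cE\sB\cE$ to the drift of $\cE$. The second term changes each conductance at a relative rate $\prec r^{-2\kappa}$. The terms from $\Gd$ contribute $2\sum_ub_u\re(h_u\cD_u)$, which as a form is $\prec r^{-2\kappa}\cE$. Finally, $|\sB-\sB^\circ|\prec r^{-2\kappa}/w$ and $\cE w^{-1}\cE\lesssim\cE$. Therefore
\begin{equation}\label{eq:ric}
 \rmd\cE=(-\cE\sB^\circ\cE+{\mathcal R})\,\rmd s-2\sum_u\re\cD_u\,\rmd V_u,\qquad |{\mathcal R}(f)|\prec r^{-2\kappa}\cE^\circ(f).
\end{equation}

For the martingale we claim that
\begin{equation}\label{eq:qv}
 \sum_ub_u\sup_{\cE^\circ(g)\le1}|\cD_u(f,g)|^2\prec r^{-4\kappa}\cE^\circ(f).
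\end{equation}
Let $\cE^\circ(g)\le1$. We apply item 2 of Lemma~\ref{th:poincare} to the minimizer in (\ref{eq:var}), with sets $S$ consisting of one point. This gives $g=\bar g+g'+g''$, where $\sum wg'^2\prec1$ and $g_x''^2\prec\gamma_x$. Now
\[
 \sum_xw_xT_{xu}\gamma_x\lesssim r^{-c}.
\]
Indeed, $\gamma_x\lesssim r^{-c}$ if $\jp x\ge r^{1/(8d)}$, and there are only $O(r^{1/8})$ other sites, at which $w=\eta\lesssim r^{-1/3}$. Hence (\ref{eq:Du}) and (\ref{eq:near}) yield
\[
 |\cD_u(f,g)|\prec r^{-2\kappa}\norm{\xi^u}+\norm{\one_{O_u}\xi^u}.
\]
In view of (\ref{eq:xiu}), it remains to bound $\sum_{u\in A_s}\sum_{x\in O_u}w_uw_x(f_x-f_u)^2$. Let $v$ be the minimizer for $f$ in (\ref{eq:var}), and let $\vartheta$ belong to $v$ as in Lemma~\ref{th:poincare}. The function $\tilde\vartheta=\vartheta+|f-v|$ satisfies $\sum w\tilde\vartheta^2\prec\cE^\circ(f)$, and $|f_x-f_u|\le\tilde\vartheta_x+\tilde\vartheta_u$ for $x\in O_u$. Since $\gamma(r)|O_u|\lesssim r^{-4\kappa}$, the double sum is $\prec r^{-4\kappa}\cE^\circ(f)$. This proves (\ref{eq:qv}). For $Y_u=(\cE^\circ)^{-1/2}(\re\cD_u)(\cE^\circ)^{-1/2}$ it implies
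\begin{equation}\label{eq:Yu}
 \Bigl\Vert\sum_ub_uY_u^2\Bigr\Vert\prec r^{-4\kappa}.
\end{equation}

Set $Z=(\cE^\circ)^{-1}(\cE-\cE^\circ)(\cE^\circ)^{-1}$, which vanishes initially. By (\ref{eq:ric0}) and (\ref{eq:ric}), the terms linear in $\cE-\cE^\circ$ cancel in its differential, and
\[
 \cE^\circ\,\rmd Z\,\cE^\circ=\bigl({\mathcal R}-(\cE-\cE^\circ)\sB^\circ(\cE-\cE^\circ)\bigr)\rmd s-2\sum_u\re\cD_u\,\rmd V_u.
\]
We integrate $\rmd Z$ up to $s$ and multiply on both sides by $\cE^\circ(s)^{1/2}$. For $s'\le s$ we have $\norm{\cE^\circ(s)^{1/2}\cE^\circ(s')^{-1/2}}\le1$. Moreover, $\norm{(\cE^\circ)^{1/2}\sB^\circ(\cE^\circ)^{1/2}}\prec1$ and $s_{\rm f}\prec1$. So by (B3) and (\ref{eq:ric}), the drift contributes $\prec r_0^{-2\kappa}$. In the martingale term we enlarge $\cE^\circ(s)$ to $\cE^\circ(s_j)$ for $s\in[s_j,s_{j+1}]$, and (\ref{eq:matrix}) with (\ref{eq:Yu}) gives the same bound. Hence, with high probability,
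\[
 \bigl\Vert(\cE^\circ)^{-1/2}(\cE-\cE^\circ)(\cE^\circ)^{-1/2}\bigr\Vert\prec r_0^{-2\kappa}\qquad\text{for all }s\le s_*.
\]
This improves (B3) and completes the proof of Proposition~\ref{th:flow}. \qed

\appendix

\section{The free Green function}

Let $M_\zeta(n)=\int\rmd k\,\rme^{\ci k\cdot n}(e(k)-\zeta)^{-1}$.

\begin{lemma}\label{th:free}
Let $E$ be regular. There is $c>0$ such that, if $\gamma=\im\zeta>0$ is small and $|\zeta-E|\lesssim\gamma$, then for all $n\in\Z^d$ and $q\in[-\pi,\pi]^d$
\begin{gather}
 |M_\zeta(0)-m|\lesssim\gamma,\qquad |M_\zeta(n)|\lesssim(1+|n|)^{-c},\label{eq:A1}\\
 \gamma\,\Bigl|\sum_nM_\zeta(n)^2\rme^{\ci q\cdot n}\Bigr|\lesssim\gamma^c,\label{eq:A2}\\
 \gamma\sum_n|M_\zeta(n)|^2(1-\cos q\cdot n)\gtrsim\min(1,|q|^2/\gamma^2),\label{eq:A3}\\
 \Omega(\zeta):=\gamma^3\sum_nn_1^2|M_\zeta(n)|^2=\frac\pi2\Phi(E)+O(\gamma),\qquad |\nabla\Omega(\zeta)|\lesssim1.\label{eq:A4}
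\end{gather}
\end{lemma}

\begin{proof}
The first bound in (\ref{eq:A1}) holds because $\cN$ is smooth near $E$. For the second, we note that no open piece of the analytic surface $\{e=E\}$ lies in a hyperplane. Otherwise $e=E$ on that whole hyperplane. This is clearly false if its normal is a coordinate vector. Any other hyperplane contains a line whose direction has no zero component, and the mean of $e$ along such a line is $0\ne E$. The surface is thus of finite type. By \cite[Ch.~VIII, Sec.~3.2]{Stein}, the Fourier transform of a smooth measure on a compact surface of finite type decays like a negative power, and the estimate is stable under small smooth perturbations. Hence
\[
 F_n(E')=\int\rmd k\,\rme^{\ci k\cdot n}\delta(e(k)-E')
\]
satisfies $|F_n|\lesssim(1+|n|)^{-c}$ near $E$, while $|F_n'|\lesssim1+|n|$. Its Cauchy integral, with a smooth cut-off around $E$, is therefore $O((1+|n|)^{-c}\ln(2+|n|))$. The remaining part of $M_\zeta(n)$ decays rapidly.

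The sum in (\ref{eq:A2}) equals
\[
 \int\frac{\rmd k}{(e(k)-\zeta)(e(k+q)-\zeta)}=\int_0^1\rmd\tau\int\frac{\rmd k}{(e_\tau(k)-\zeta)^2}.
\]
Here, after a shift of $k$, $e_\tau(k)=2\sum_ja_j\cos k_j$ with $a_j=|\tau+(1-\tau)\rme^{\ci q_j}|\in[|1-2\tau|,1]$. For all $\tau\ne1/2$,
\[
 I_\tau:=\int\frac{\rmd k}{|e_\tau-\zeta|^2}\lesssim\frac{|\ln\gamma|}{\gamma\,|1-2\tau|^{1/2}}.
\]
This is trivial if $\max_ja_j\le|E|/(8d)$. Otherwise it follows from $\gamma I_\tau\le\int_0^\infty\rmd t\,\rme^{-\gamma t}\prod_j|J_0(2a_jt)|$ and the Bessel function bound $|J_0(t)|\lesssim(1+t)^{-1/2}$, applied to the largest $a_j$ and to one other.

Let $\delta=\gamma^{1/8}$, and call $\tau$ bad if $E$ is within $\delta$ of one of the numbers $2\sum_j\pm a_j$. The product of $E-2\sum_j\pm a_j$ over all signs is a polynomial in $\tau$ of degree at most $2^d$. Its value at $\tau=0$ is nonzero and independent of $q$. By the Remez inequality, the bad set has measure $O(\delta^c)$, and so it contributes $O(\gamma^{-1}\delta^{c/2}|\ln\gamma|)$. The distance from $e_\tau(k)$ to the set of numbers $2\sum_j\pm a_j$ is at most $\sum_j|\partial_je_\tau(k)|$. If $\tau$ is not bad, it follows that $|\nabla e_\tau|\gtrsim\delta$ wherever $|e_\tau-E|\le\delta/2$. One integration by parts then bounds the $k$-integral by $C\delta^{-2}(1+I_\tau^{1/2})$. This proves (\ref{eq:A2}).

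Let $f_q(k)=e(k+q)-e(k)$. The left hand side of (\ref{eq:A3}) is
\[
 \frac\gamma2\int\frac{\rmd k\,f_q(k)^2}{|e(k)-\zeta|^2|e(k+q)-\zeta|^2}\gtrsim\frac1\gamma\int_{|e-E|\le\gamma}\rmd k\,\min(1,f_q(k)^2/\gamma^2).
\]
The function $f_q$ has the form $\sum_j(u_j\cos k_j+v_j\sin k_j)$, with $|u|+|v|$ comparable to $|q|$. No nonzero function of this form vanishes on $\{e=E\}$. Indeed, the reflections $k_j\to-k_j$ would give $v=0$. Then $u$ would be orthogonal to an open piece of the affine hyperplane $\{\sum_jX_j=E/2\}$, which spans $\R^d$. By compactness, $|f_q|\gtrsim|q|$ on a ball of fixed radius centred on the surface, and (\ref{eq:A3}) follows.

Finally, $\Omega=\gamma^3\int\rmd k\,(\partial_1e)^2|e-\zeta|^{-4}$. Let $\chi$ be a smooth cut-off around $E$. Up to $\gamma^3$ times a smooth function, $\Omega$ equals $\int\rmd t\,(\chi\Phi)(\re\zeta+\gamma t)(1+t^2)^{-2}$. This gives (\ref{eq:A4}).
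\end{proof}

\section{Uniqueness for the limit equation}\label{sec:unique}

\begin{proof}[Proof of Lemma \ref{th:unique}]
Integration by parts gives $\frac{\rmd}{\rmd t}\int\rmd p_t\,U=\int\rmd p_t\,\cL U$ for $U\in\cU$. Hence $\pi_D$ satisfies the identity of the Lemma with $a=1$.

Let $\nu$ be any solution. By elliptic regularity, away from the origin it has a smooth integrable density $g\ge0$ with $g=D\cL g$. A component $g_l(r)$ of $g$ along a spherical harmonic of degree $l$ satisfies
\[
 g_l''+\frac{d-\beta+1}rg_l'-\frac{l(l+d-2)}{r^2}g_l=\frac{r^{\beta-2}}Dg_l.
\]
The solutions are $r^{-(d-\beta)/2}$ times modified Bessel functions of the argument $2r^{\beta/2}/(\beta\sqrt D)$ and of the order
\[
 n_l=\beta^{-1}\sqrt{(d-\beta)^2+4l(l+d-2)}.
\]
Integrability at infinity leaves only $K_{n_l}$. Since $g\ge0$, we have $|g_l|\le C_lg_0$. For $l\ge1$ the ratio $K_{n_l}/K_{n_0}$ is unbounded at the origin, and so $g_l=0$. Thus $g$ is determined up to a constant factor, and $\nu=a_0\delta_0+a_1\pi_D$. The identity now reads
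\[
 (a_0+a_1)U(0)-a_0D\,(\cL U)(0)=aU(0).
\]
The values $U(0)$ and $(\cL U)(0)$ can be chosen independently in $\cU$. Therefore $a_0=0$ and $a_1=a$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGM} E.~Bacry, S.~Ga\"iffas and J.-F.~Muzy, Concentration inequalities for matrix martingales in continuous time, Probab. Theory Related Fields {\bf 170} (2018) 525--553.

\bibitem{BDH} A.~Black, R.~Drogin and F.~Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, arXiv:2506.06468.

\bibitem{B1} J.~Bourgain, On random Schr\"odinger operators on $\Z^2$, Discrete Contin. Dyn. Syst. {\bf 8} (2002) 1--15.

\bibitem{B2} J.~Bourgain, Random lattice Schr\"odinger operators with decaying potential: some higher dimensional phenomena, Lecture Notes in Math. {\bf 1807}, Springer, 2003, 70--98.

\bibitem{Chen} T.~Chen, Localization lengths for Schr\"odinger operators on $\Z^2$ with decaying random potentials, arXiv:math-ph/0503064.

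\bibitem{CT} J.~M.~Combes and L.~Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Commun. Math. Phys. {\bf 34} (1973) 251--270.

\bibitem{DZ} D.~Damanik and Z.~Zhao, Ballistic transport for discrete multi-dimensional Schr\"odinger operators with decaying potential, arXiv:2507.04988.

\bibitem{DY} S.~Dubova and K.~Yang, Quantum diffusion and delocalization in one-dimensional band matrices via the flow method, preprint (2024).

\bibitem{ESY} L.~Erd\H{o}s, M.~Salmhofer and H.-T.~Yau, Quantum diffusion for the Anderson model in the scaling limit, Ann. Henri Poincar\'e {\bf 8} (2007) 621--685.

\bibitem{EY} L.~Erd\H{o}s and H.-T.~Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation, Comm. Pure Appl. Math. {\bf 53} (2000) 667--735.

\bibitem{Gao} Y.~Gao, Quantum diffusion at fixed weak disorder in the three-dimensional Anderson model, arXiv:2612.44282.

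\bibitem{JL} V.~Jak\v{s}i\'c and Y.~Last, Spectral structure of Anderson type Hamiltonians, Invent. Math. {\bf 141} (2000) 561--577.

\bibitem{KLS} A.~Kiselev, Y.~Last and B.~Simon, Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators, Commun. Math. Phys. {\bf 194} (1998) 1--45.

\bibitem{LSZ} S.~Liu, Y.~Shi and Z.~Zhang, Extended states for the random Schr\"odinger operator on $\Z^d$ ($d\ge5$) with decaying Bernoulli potential, arXiv:2505.04077.

\bibitem{OA1} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint (2026), github.com/openai/math.

\bibitem{OA2} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint (2026), github.com/openai/math.

\bibitem{SW} B.~Simon and T.~Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, Comm. Pure Appl. Math. {\bf 39} (1986) 75--90.

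\bibitem{vSW} P.~von Soosten and S.~Warzel, Random characteristics for Wigner matrices, Electron. Commun. Probab. {\bf 24} (2019).

\bibitem{Sta} G.~Stampacchia, Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus, Ann. Inst. Fourier {\bf 15} (1965) 189--257.

\bibitem{Stein} E.~M.~Stein, {\em Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{YY} F.~Yang and J.~Yin, Delocalization and bulk universality for finite-volume Anderson models at weak disorder, arXiv:2612.36895.

\bibitem{YauYin} H.-T.~Yau and J.~Yin, Delocalization of one-dimensional random band matrices, preprint (2025).

\end{thebibliography}

\end{document}
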